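\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Embedded Minimal Surfaces of Genus $\gamma$ with $r\le\gamma+2$ Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $r\ge3$ and every $\gamma\ge r-2$ we construct a complete, embedded minimal surface in $\R^3$ of finite total curvature, with genus $\gamma$ and $r$ ends. This is the existence half of the finite topology conjecture of Hoffman and Meeks. The surfaces have two vertical planes of symmetry. Those of genus $r-2$ and $r-1$ have planar middle ends. The others are obtained from these by joining two adjacent planar ends with a distant ring of small necks.
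\end{abstract}

\maketitle

\section*{Introduction}

Hoffman and Meeks conjectured that an orientable surface of genus $\gamma$ with $r\ge3$ ends can be properly and minimally embedded in $\R^3$ if and only if $r\le\gamma+2$; see \cite[Conjecture 5.1]{pe}. We prove the ``if'' statement.

\begin{main}
For all integers $r\ge3$ and $\gamma\ge r-2$ there is a complete, properly embedded minimal surface in $\R^3$ of finite total curvature that has genus $\gamma$ and $r$ ends.
\end{main}

The case $r=3$ is due to Costa \cite{co} and to Hoffman and Meeks \cite{hm}, so we assume $r\ge4$. We begin with surfaces of genus $r-2$ and $r-1$, which we call \emph{towers}. A tower has two catenoid ends and $r-2$ planar ends, and two vertical planes of symmetry cut it into four disks. In Section~1 this description leads to the Weierstrass data (Theorem~1), and the period problem becomes the search for a critical point of a function of finitely many variables. Theorem~2 of Section~2 provides critical points that cannot be removed by perturbing the function. Theorem~3 of Section~3 shows that every tower is embedded, by cutting a quarter of it into graphs.

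In Section~4 we add any even number of handles to a tower without changing the number of ends (Theorem~4). The handles are small catenoid necks, placed near the vertices of a very large regular polygon between two planar ends. We do not need to know that the towers are nondegenerate. Theorems 1--4 together give the Main Theorem.

\bigskip

To our knowledge, there was no $r\ge4$ for which all genera $\gamma\ge r-2$ were known to occur. Wohlgemuth \cite{wo} found examples with four ends. Kapouleas \cite{ka} and Traizet \cite{tr} obtained arbitrarily many ends, at the price of a large genus. The closest work is that of Weber and Wolf \cite{ww}, who treat odd $r$ and $\gamma\ge r-2$. Their surfaces are shown to be embedded only outside a compact set. For odd $r$ our towers are of the kind they consider, but we do not use their results. We say nothing about the ``only if'' half of the conjecture. On that side, Meeks, P\'erez and Ros \cite{mpr} bound $r$ by a function of $\gamma$.

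Our plan for the towers is the one Hoffman, Karcher and Wei \cite{hkw} used for the periodic genus-one helicoid. The symmetries determine the Weierstrass data up to parameters. The periods are closed by a topological argument that rests on estimates at the boundary of the parameter space. Embeddedness is then proved for every solution by a decomposition into graphs. Three further ideas are borrowed. Making a harmonic map conformal by varying the conformal structure goes back to Douglas and Courant \cite{cou}. Optimizing under a reflection group, and showing that a small handle improves the optimum, is modelled on Karpukhin, Kusner, McGrath and Stern \cite{kkms}. The forces between small necks are those of Traizet \cite{tr}.

\section{Determination of the Weierstrass Representation}

\subsection{The period problem as a variational problem}

Let $\Sigma$ be a compact Riemann surface with finitely many punctures. Suppose that each end is identified with $\{|w|>L\}$ by a conformal or anticonformal coordinate $w$, and is assigned a real number $\beta_j$, with $\sum\beta_j=0$. On the $j$th end put $S=(\Re w,\Im w,\beta_j\log|w|)$. Up to a translation, there is a unique harmonic map
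$$X=(x_1,x_2,x_3):\Sigma\to\R^3$$
such that $X-S$ is bounded on every end. It is single valued by construction. It is conformal, and hence minimal, when its Hopf differential $Q$ vanishes. In a coordinate $\zeta$ of either orientation we represent $Q$ by the holomorphic function $q=\partial_\zeta X\cdot\partial_\zeta X$. On the ends, $q=O(w^{-2})$, so $Q$ has at most double poles at the punctures.

The renormalized energy is
\begin{equation}\label{W}
W=\lim_{\rho\to\infty}\Bigl(\int_{\Sigma\setminus\{|w|>\rho\}}|\nabla X|^2-\sum_j\oint_{|w|=\rho}(2X-S)\cdot\partial_{|w|}S\Bigr).
\end{equation}
Suppose we cut $\Sigma$ along a closed curve in a chart $\zeta$, and reglue after displacing the inner side by the flow of a holomorphic vector field $V(\zeta)\partial_\zeta$. Then
\begin{equation}\label{var}
\dot W=c_0\Re\frac1{2\pi i}\oint Vq\,d\zeta,
\end{equation}
where $c_0\ne0$ is an absolute real constant. This is the classical first variation formula. The map $X$ minimizes \eqref{W} among maps with the same behavior at the ends, so only the change of conformal structure contributes to $\dot W$. That contribution is the pairing of $Q$ with a Beltrami differential, and Stokes' theorem turns it into \eqref{var}.

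\subsection{The Ansatz for the towers}

Fix $m=r-2\ge2$ and $n\in\{m,m+2\}$. A \emph{configuration} consists of numbers
$$0<p_1<\dots<p_m,\qquad 0<s_1<\dots<s_n.$$
Put $p_0=0$ and $p_{m+1}=\infty$. The \emph{vertices} $p_j$ and $-s_k$ cut the extended real axis of the $t$-plane into arcs. We say that $(0,p_1)$ has type~2, and let the types 1 and 2 alternate. Let $K_\nu$ be the union of the closed arcs of type $\nu$.

Let $\Sigma$ be the double cover of the $t$-sphere branched at the vertices, punctured over $p_0,\dots,p_{m+1}$. It has $r$ ends and genus $(m+n)/2$, which is $r-2$ or $r-1$. It consists of four copies of the upper half-plane $\mathbb H$, permuted by the reflections in the arcs of the two types.

Near $p_j$ write $\tau=|t-p_j|$, and near $\infty$ write $\tau=1/|t|$. Given $a=(a_0,\dots,a_{m+1})>0$, let $w$ be the coordinate at $p_j$ that has $|w|=a_j\tau^{-1/2}$, maps $\mathbb H$ locally into the first quadrant, and is real on the arc of type~2. These coordinates are alternately conformal and anticonformal. Take $\beta_0=-2$, $\beta_{m+1}=2$ and all other $\beta_j=0$. Then
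$$x_3=\log|t|,\qquad x_\nu=\sum_ja_jU^\nu_j\quad(\nu=1,2)\quad\text{on }\mathbb H.$$
Here $U^\nu_j$ is the positive harmonic function on $\hat\C\setminus K_\nu$ that is even in $\Im t$, vanishes on $K_\nu\setminus\{p_j\}$, and has at each $p_k$, along the arc not in $K_\nu$, an expansion
$$U_j^\nu=\delta_{jk}\tau^{-1/2}+G^\nu_{jk}\tau^{1/2}+O(\tau^{3/2}).$$

The matrices $G^\nu$ have the following standard properties.
\begin{enumerate}
\item[(G1)] They are symmetric, with positive entries off the diagonal, and they are analytic in the vertices.
\item[(G2)] The entries $G^\nu_{jk}$ vary continuously when vertices merge, provided the arcs adjacent to $p_j$ and $p_k$ do not collapse. Isolated points of the limit of $K_\nu$ are discarded.
\end{enumerate}
Symmetry is Green's formula, and positivity is the Hopf lemma in the coordinate $\sqrt{t-p_k}$. Analyticity holds because $\partial U^\nu_j$ is an abelian differential determined by its polar part and by linear period conditions. For (G2), note that $U^\nu_j$ is dominated by the explicit function obtained when $K_\nu$ is just the arc at $p_j$, and that isolated points are removable for bounded harmonic functions.

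Put $G=G^1+G^2$. Green's formula applied to \eqref{W} gives
\begin{equation}\label{W0}
W=2\pi\bigl(4\log(a_0a_{m+1})-a^TGa\bigr).
\end{equation}
By scaling $t$ we may assume $a_0=a_{m+1}$. Let $\cP$ be the space of all configurations together with such an $a$.

\begin{lemma}\label{test}
Let $Q$ be a holomorphic quadratic differential on $\Sigma$ that respects both reflections and has at most double poles at the punctures. If the integrals \eqref{var} belonging to all the parameters of $\cP$ vanish, then $Q=0$.
\end{lemma}

\begin{proof}
We have $Q=q(t)\,dt^2$ with $q$ real and rational. Its poles are at most simple at the $-s_k$ and at most double at the $p_j$. Moving a vertex corresponds to $V=1$, and changing $a_j$ to $V=t-p_j$. Hence $q$ has no poles in $\C\setminus\{0\}$, and $q=C/t^2$. The integral belonging to $a_0=a_{m+1}$ is a nonzero multiple of $C$.
\end{proof}

\subsection{An inequality at the planar ends}

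Suppose that $a>0$ satisfies
\begin{equation}\label{planar}
(Ga)_j=0\qquad(1\le j\le m),
\end{equation}
as it does at a critical point of $W$. To the right of $p_j$, the one of $x_1,x_2$ that does not vanish is $a_j\tau^{-1/2}(1+\rho_j\tau+\cdots)$ for some $\rho_j$. By \eqref{planar}, the other is $a_j\tau^{-1/2}(1-\rho_j\tau+\cdots)$ to the left of $p_j$.

\begin{lemma}\label{ratio}
We have $\rho_m\ge0$, and for $1\le j<m$,
$$\rho_j\ge\frac3{2(p_{j+1}-p_j)},\qquad p_{j+1}\ge4p_j.$$
\end{lemma}

\begin{proof}
The function that is positive on $(p_m,\infty)$ dominates $a_m\Re(t-p_m)^{-1/2}$, by the maximum principle. So $\rho_m\ge0$.

Let $d=p_{j+1}-p_j$. The function that is positive on $(p_j,p_{j+1})$ dominates
$$\frac{a_j}{\sqrt d}\Re\sqrt{\frac{p_{j+1}-t}{t-p_j}}+\frac{a_{j+1}}{\sqrt d}\Re\sqrt{\frac{t-p_j}{p_{j+1}-t}}.$$
Comparing the expansions at the two endpoints gives
$$\tfrac12+d\rho_j\ge a_{j+1}/a_j,\qquad\tfrac12-d\rho_{j+1}\ge a_j/a_{j+1}.$$
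If $\rho_{j+1}\ge0$, it follows that $\frac12+d\rho_j\ge2$. The first inequality follows by descending induction. In the variable $1/t$, the statement $\rho_j\ge0$ becomes $\rho_j\le1/(2p_j)$. This gives the second inequality.
\end{proof}

\subsection{The Gauss map}

Put $z=\log t=h+i\psi$, so that $\mathbb H$ is the strip $0<\psi<\pi$.

\begin{theorem}
At a critical point of $W$ in $\cP$, the map $X$ is a complete minimal immersion of finite total curvature, with two catenoid ends and $m$ planar ends. Its height differential is $dz$. Up to a rigid motion, its Gauss map is
\begin{equation}\label{g}
g=C\,t^{1/2}\prod_{k=1}^n(1+t/s_k)^{(-1)^{k-1}/2}\prod_{j=1}^m(1-t/p_j)^{3(-1)^j/2},\qquad C>0.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{test}, $Q=0$. Write $x_\nu=\Re f_\nu(z)$, so that $f_1'^2+f_2'^2=-1$. The function $g=f_1'+if_2'$ has no zeros, and we write $g=e^{u+i\theta}$. Then $f_1'=(g-g^{-1})/2$ and $f_2'=(g+g^{-1})/2i$, so
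\begin{equation}\label{level}
\partial_\psi x_1=-\cosh u\,\sin\theta,\qquad\partial_\psi x_2=\cosh u\,\cos\theta.
\end{equation}

On an arc of type $\nu$, the inner normal derivative of $x_\nu$ is positive and that of the other function is zero. This determines $\theta$ modulo $2\pi$ on each arc. The derivatives $f_\nu'$ have exact order $-3/2$ at the planar ends. By the Hopf lemma they have exact order $-1/2$ at the $-s_k$. So $\theta$ jumps by $\pm3\pi/2$ and by $\pm\pi/2$ at these points, and its boundary values are
\begin{equation}\label{theta}
\begin{array}{lll}
\text{for }t>0:&\theta=0\ \text{ on type 2},&\theta=3\pi/2\ \text{ on type 1};\\
\text{for }t<0:&\theta=\pi\ \text{ on type 2},&\theta=\pi/2\ \text{ on type 1}.
\end{array}
\end{equation}
Since $\theta$ is bounded, \eqref{g} follows. The metric $\cosh^2u\,|dz|^2$ is regular on $\Sigma$, and the remaining statements can be read off from $S$.
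\end{proof}

These surfaces are the towers. The numbers $\log p_j$ are the heights of the planar ends, and the $-s_k$ are saddle points on the vertical axis.

We will use two operations to reduce the number of cases. Interchanging $x_1$ and $x_2$ replaces $(u,\theta)$ by $(-u,3\pi/2-\theta)$. The reflection $h\mapsto-h$ replaces $(u,\theta)$ by $(-u,\theta)$. Both preserve \eqref{theta} and the validity of Lemma~\ref{ratio}.

\section{Existence}

For an isolated invariant set $\cK$ of a vector field, let $CH(\cK)$ be its Conley index in \v Cech cohomology with $\mathbb Z_2$ coefficients. We use the following facts \cite{con}.
\begin{enumerate}
\item[(C1)] The index is constant under homotopies that keep a fixed neighborhood isolating. In particular it is unchanged by perturbations of the field that are small in $C^0$. It vanishes for the empty set.
\item[(C2)] The index of a nonempty attractor is nonzero. Taking the product with a nondegenerate zero of a gradient field only shifts the degree.
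\item[(C3)] Suppose that a linear involution $\iota$ preserves the field and $\cK$. If the fixed part $\cK^\iota$ has nonzero index in the fixed subspace, then $CH(\cK)\ne0$.
\end{enumerate}
Fact (C3) is Smith's inequality \cite[Chapter III]{br}, applied to an invariant index pair \cite{fl}.

\begin{theorem}
Let $m\ge2$ and $n\in\{m,m+2\}$. There is a compact set $\cK$ of critical points of $W$ in $\cP$ that is an isolated invariant set for $\nabla W$ and has $CH(\cK)\ne0$. In particular, towers of genus $r-2$ and $r-1$ exist.
\end{theorem}

The substitution $t\mapsto1/t$ induces an involution $\iota$ of $\cP$ that preserves $W$. It is linear in logarithmic coordinates, and we use an invariant Euclidean metric. In Section~2.1 we solve an extremal problem among the configurations fixed by $\iota$, which we call \emph{symmetric}. In Section~2.2 we show that the set of all critical points is compact. Section~2.3 combines the two.

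\subsection{A minimum among symmetric configurations}

For a configuration, let
$$f=\sup\{a^TGa:\ a\ge0,\ a_0=a_{m+1}=1\},$$
and let $G_P=(G_{jk})_{1\le j,k\le m}$. Call the configuration \emph{admissible} if $f<\infty$. By (G1) this happens exactly when $G_P$ is negative definite. In that case the supremum is attained at a unique $a$, which is positive and satisfies \eqref{planar}. So Lemma~\ref{ratio} applies to every admissible configuration.

\begin{proposition}\label{min}
Among symmetric configurations, $f$ attains a finite positive minimum.
\end{proposition}

We need three lemmas.

\begin{lemma}\label{nonempty}
If $n=m$, there is an admissible symmetric configuration.
\end{lemma}

\begin{proof}
Take $p_j=s_j=N^{j-(m+1)/2}$, and let $N\to\infty$. At the scale of $p_j$, the vertices converge to $0,1,\infty,-1$. By the argument for (G2), the matrix $(\sqrt{p_jp_k}\,G_{jk})_{1\le j,k\le m}$ converges to a multiple of the identity. The multiple is the value $G_{11}$ for these four vertices, and we show that it is negative.

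The function with its pole at $1$ that vanishes on $(-1,0)\cup(1,\infty)$ has complex derivative proportional to
$$(t-c)(1-t)^{-3/2}(t(t+1))^{-1/2}.$$
It vanishes at both ends of $(-\infty,-1)$, so $c<-1$. Its coefficient of $\tau^{1/2}$ at $1$ is $\rho=\frac1{1-c}-\frac34<-\frac14$. The other function is obtained by $t\mapsto1/t$, and has coefficient $\rho+\frac12$. The sum is negative.
\end{proof}

\begin{lemma}\label{open}
Every admissible symmetric configuration with $n=m$ can be perturbed to a symmetric configuration with $n=m+2$ and smaller $f$.
\end{lemma}

\begin{proof}
Add the vertices $-e^{d}$ and $-e^{-d}$, with $d$ small. It suffices to show that every entry of $G$ strictly decreases.

If $m$ is even, one of the sets $K_\nu$ gains a short interval around $-1$, and the other loses it. This interval has harmonic measure at least $c/|\log d|$ from any fixed point, and the first family $U_j^\nu$ is bounded below on it. So the entries of the first matrix drop by at least $c'/|\log d|$. The new functions of the second family are $O(\sqrt d)$ on the interval, so the entries of the second matrix rise by $O(\sqrt d)$.

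If $m$ is odd, then $-1$ is already a vertex. Fix $\nu$, and let $A_j>0$ be the coefficient of $\tau^{1/2}$ in $U_j^\nu$ at $-1$. Put $T=\pm(t+1)/d$, with the sign chosen so that the new $K_\nu$ converges to $(-\infty,-1]\cup[0,1]$. The new $U^\nu_j$ lies between the two functions obtained by replacing this set with a half-line ending at $T=1$ or at $T=-1$. Hence, after division by $\sqrt d$, it converges to $A_jU_*$, where
$$U_*=\Re\int_1^T\frac{(T-c)\,dT}{2\sqrt{T(T^2-1)}}=\Re\bigl(T^{1/2}+c\,T^{-1/2}+\cdots\bigr).$$
As $U_*$ vanishes at $-1$ and $0$, we have $-1<c<0$. By Green's formula, $G^\nu_{jk}$ changes by $c\,d\,A_jA_k+o(d)$, which is negative.
\end{proof}

\begin{lemma}\label{holo}
Let $F$ be holomorphic in $\mathbb H$ and alternately real and imaginary on the arcs. Suppose that $F$ is bounded, except for poles of order $\frac12$ at some of the $p_j$, with $|F|\sim\alpha_j\tau^{-1/2}$. Put $\alpha_j=0$ at the other $p_j$. If the one of $\Re F$, $\Im F$ that vanishes on $K_\nu$ has poles of opposite signs at $p_j$ and $p_k$, then
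$$\alpha^TG\alpha\ge4G^\nu_{jk}\alpha_j\alpha_k>0.$$
\end{lemma}

\begin{proof}
The two functions are $\sum_j\alpha^\nu_jU^\nu_j$, $\nu=1,2$, with $\alpha^\nu_j=\pm\alpha_j$. They come from a single Laurent expansion at each pole, so the ratios of their first two coefficients are opposite. Thus $\sum_\nu(\alpha^\nu)^TG^\nu\alpha^\nu=0$. Subtract this from $\alpha^TG\alpha$ and use (G1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{min}]
By Lemmas~\ref{nonempty} and~\ref{open}, the infimum of $f$ is finite. We claim that every admissible symmetric configuration satisfies
\begin{equation}\label{lower}
f\ge c\,p_m,
\end{equation}
with an absolute constant $c>0$. Apply Lemma~\ref{holo} to
$$F=(1+t)^{(m+2-n)/2}\,t^{-1/2}\prod_k(t+s_k)^{1/2}\prod_j(t-p_j)^{-1/2}.$$
By symmetry $\alpha_0=\alpha_{m+1}=1$. Counting factors gives $\alpha_m^2\ge p_m(p_m+s_n)$. The function $\Im F$ vanishes on $(p_m,\infty)$, and its poles at $p_m$ and $\infty$ have opposite signs.

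Let $\nu$ be the type of $(p_m,\infty)$. Then $U^\nu_{m+1}\ge\Im\sqrt{t+s_n}$ on $\mathbb H$. At the point $p_m(1+i/4)$ this is at least $c\,p_m(p_m+s_n)^{-1/2}$. By Lemma~\ref{ratio}, the disk $|t-p_m|<p_m/2$ contains no vertex other than $p_m$. The Harnack and Hopf inequalities in this slit disk give
$$G^\nu_{m,m+1}\ge c\,p_m^{1/2}(p_m+s_n)^{-1/2}.$$
This proves \eqref{lower}.

Now take a minimizing sequence. By \eqref{lower}, symmetry and Lemma~\ref{ratio}, we may assume that $p_1,\dots,p_m$ converge to distinct points of $(0,\infty)$. The other $n+2$ vertices converge in $[-\infty,0]$. The type changes at a limit point exactly when an odd number of vertices merge there.

Suppose that at most $m$ such changes $v$ remain. Then
$$F=\prod_{v\ne\infty}(t-v)^{1/2}\prod_j(t-p_j)^{-1/2}$$
has poles only at $p_1,\dots,p_m$. The part of $F$ that vanishes on $(p_1,p_2)$ has opposite signs at $p_1$ and $p_2$. By Lemma~\ref{holo}, $\alpha^TG_P\alpha>0$ in the limit. By (G2), this contradicts admissibility.

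So if $n=m$, no vertices merge. If $n=m+2$, a merger away from $-1$ occurs twice, by symmetry, and removes at least four changes. The only possibility left is that the limit is a symmetric configuration with $m$ saddles. By (G2), its value of $f$ is at most the infimum, and this contradicts Lemma~\ref{open}. Hence the limit is a minimizer.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{compact}
The critical points of $W$ form a compact subset of $\cP$.
\end{proposition}

\begin{proof}
Take a sequence of critical points. We pass to subsequences without comment. The heights $\log p_1,\dots,\log p_m$ and $\log s_1,\dots,\log s_n$ fall into \emph{clusters}: differences stay bounded within a cluster and tend to infinity between clusters. We call the part of the strip between two consecutive clusters a \emph{gap}.

By \eqref{g}, $u$ differs from a linear function of $h$ by a bounded amount along the midline of a gap. The slope is the difference of the two boundary values of $\theta$, divided by $\pi$. So it is $\pm\frac12$ or $\pm1$, and in the second case we call the gap \emph{steep}. Beyond the first and the last cluster, the slope is $\pm\frac12$.

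Let $u_0$ be the value of $u$ on the midline at the height of a vertex of a given cluster. After a translation, $e^{-u_0}g$ converges in the open strip to a function without zeros. We call the cluster \emph{flat} if $|u_0|\to\infty$.

Consider a disk of radius $d\le\pi/2$ in the strip that touches an arc of type $\nu$. At the point of contact the normal derivative of $x_\nu$ is $\cosh u$. Since $x_\nu>0$, Harnack's inequality gives
\begin{equation}\label{hopf}
x_\nu(\text{center})\le2d\,\cosh u(\text{point of contact}).
\end{equation}
Note also that, by \eqref{g}, $u$ has a zero between any two consecutive planar ends and between any two consecutive saddles.

\smallskip
\emph{Step 1: flat clusters.} Near a flat cluster, $e^{-|u_0|}\nabla x_\nu$ has a nonzero limit. Harnack's inequality then gives $x_\nu\ge c\,e^{|u_0|}$ on the midline, for both $\nu$. By \eqref{hopf}, $u$ has no zero on the boundary at bounded distance from the cluster. So the cluster contains at most one planar end $P$ and at most one saddle $S$. If $u_0\to+\infty$, these are poles of $g$, and by \eqref{theta} the slopes below and above the cluster are
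$$P:\ (\tfrac12,-1)\text{ or }(1,-\tfrac12);\qquad S:\ (1,\tfrac12)\text{ or }(-\tfrac12,-1);\qquad PS:\ (1,-1).$$
If $u_0\to-\infty$, all signs are reversed. Thus every flat cluster borders a steep gap, and $|u|$ decreases as one enters a steep gap from a flat cluster.

\smallskip
\emph{Step 2: both ends of a steep gap are flat.} Near a cluster that is not flat, there are boundary points of both types at which $u$ stays bounded. This is clear for an arc whose length is bounded below, and a collapsing arc contains a zero of $u$. By \eqref{hopf}, $x_1$ and $x_2$ converge to nonnegative harmonic functions on the strip. If the cluster bordered a steep gap, one of the limits would be asymptotic to a nonzero multiple of $e^{|h|}\cos\psi$, which changes sign.

\smallskip
\emph{Step 3: there is only one cluster.} Otherwise some cluster is flat, and so there is a steep gap. Consider any steep gap. We may assume that both its sides have type 2, so that its slope is $1$. Let $p,-s$ be the vertices of the cluster above it, and $p',-s'$ those of the cluster below. Terms belonging to absent vertices are to be omitted from the formulas. Put
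$$\Lambda=\frac1p+\frac1s,\qquad\Lambda'=p'+s',\qquad A=\lim\frac1{p\Lambda},\qquad A'=\lim\frac{p'}{\Lambda'}.$$
For some $B>0$, apart from the factors of the more distant clusters, which tend to $1$,
$$g=Bt\,(1+s'/t)^{1/2}(1-p'/t)^{3/2}(1+t/s)^{-1/2}(1-t/p)^{-3/2}.$$
By Steps 1 and 2, $B/\Lambda\to\infty$ and $1/(B\Lambda')\to\infty$.

Let $D$ be the value of $x_1$ at $t=1/B$. Integrate $dx_1=\frac12\Re(g-g^{-1})\,dz$ from this point to an arc of type 1 at the upper cluster, where $x_1=0$. Since
$$\int_0^t(1+t/s)^{-1/2}(1-t/p)^{-3/2}dt=\frac2\Lambda\Bigl(\sqrt{\frac{1+t/s}{1-t/p}}-1\Bigr),$$
we find $D\sim B/\Lambda$. In the same way, the lower cluster gives $D\sim1/(B\Lambda')$.

The function $x_2$ vanishes on both sides of the gap. By \eqref{level}, the constant term of the Laurent series of $g+g^{-1}$ in the gap is therefore zero. This term is
$$B\Lambda'\bigl(\tfrac12-2A'+o(1)\bigr)+\frac\Lambda B\bigl(\tfrac12-2A+o(1)\bigr).$$
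Both coefficients are asymptotic to $1/D$, so
\begin{equation}\label{balance}
A+A'=\tfrac12.
\end{equation}

A cluster $P$ contributes $1$ to the left side, so no flat cluster is of this kind. A cluster $S$ contributes $0$, so there must be a flat cluster $PS$. Its contributions to its two gaps add up to $1$. By \eqref{balance} both equal $\frac12$, and both neighboring clusters are of the kind $S$.

Beyond a cluster $S$, the function $|u|$ increases with slope $\frac12$. By Step 1, a further cluster could only be a flat cluster $P$. So there are no further clusters, and $m=1$. This is a contradiction.

\smallskip
\emph{Step 4: vertices do not merge.} The single cluster contains $m\ge2$ planar ends, so it is not flat. As in Step 2, $x_1$ and $x_2$ have positive limits. The planar ends stay apart, by Lemma~\ref{ratio}.

Suppose that several saddles merge. Then there is a collapsing arc, of type $\nu$ say, such that the limit of $x_\nu$ satisfies the Neumann condition on at least one side of the limit point. This limit is therefore at least $c\sqrt d$ at a distance $d$ along the normal. Applying \eqref{hopf} at a zero of $u$ on the collapsing arc gives $c\sqrt d\le2d$, which is false for small $d$.

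Thus, after a translation in $h$, the configuration and the constant in \eqref{g} converge. Hence $a$ converges to a positive vector. The normalization $a_0=a_{m+1}$ shows that the translation is bounded.
\end{proof}

\subsection{The proof of Theorem 2}

Over the admissible configurations, write $(a_1,\dots,a_m)$ as the solution of \eqref{planar} plus a vector $y$. Then \eqref{W0} becomes
$$W=2\pi\bigl(8\log a_0-a_0^2f\bigr)-2\pi\,y^TG_Py.$$
By Proposition~\ref{min}, the first term has a maximum $W_*$ on the fixed subspace of $\iota$. Let $\cK$ be the set of all critical points in $\cP$ with $W=W_*$. By Proposition~\ref{compact} and analyticity, $W$ has finitely many critical values. So $\cK$ is compact and is an isolated invariant set.

Every critical point is admissible, by \eqref{planar} and (G1). A critical point of the restriction of $W$ to the fixed subspace is critical in $\cP$. Hence $\cK^\iota$ consists of the maxima of the first term, with $y=0$. These maxima form an attractor for the gradient of the first term. The positive definite form $-y^TG_Py$ can be deformed to $|y|^2$ without changing the critical points. By (C1) and (C2), $\cK^\iota$ has nonzero index. By (C3), so has $\cK$. \qed

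\section{Embeddedness}

\begin{theorem}
Every tower is embedded.
\end{theorem}

The horizontal planes of the planar ends cut the quarter $X(\mathbb H)$ into $m+1$ slabs. We show that these are graphs, alternately over the two planes of symmetry. This requires control of the Gauss map along the cuts.

\subsection{The Gauss map at the height of a planar end}

\begin{proposition}\label{cut}
On each semicircle $|t|=p_j$ in $\mathbb H$, $1\le j\le m$, we have $\pi/2<\theta<\pi$.
\end{proposition}

\begin{proof}
By the two operations described after Theorem~1, it suffices to prove $\theta<\pi$ in the case where $\theta=0$ to the left of $p_j$ and $\theta=3\pi/2$ to the right. Scale $t$ so that $p_j=1$. Write $b=p_{j+1}$, which may be infinite.

We compare $g$ with $g_0=t(1-t)^{-3/2}$. Let $\delta=\theta-\arg g_0$. By \eqref{theta}, its boundary values satisfy
$$\delta\le0\ \text{ on }(-\infty,0),\qquad\delta\ge0\ \text{ on }(0,1),$$
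$$\delta=0\ \text{ on }(1,b),\qquad-\tfrac{3\pi}2\le\delta\le0\ \text{ on }(b,\infty).$$
They also vanish just to the left of $1$. Near $1$ we have $g=2if_2'+O(\tau^{3/2})$. From the definition of $\rho_j$, it follows that the derivative of $\log(g/g_0)$ at $t=1$ is $-\rho_j$. By Poisson's formula,
$$\frac1\pi\int_\R\frac{\delta(y)\,dy}{(1-y)^2}=-\rho_j.$$

If $|t|=1$, then $|t-y|^2-(1-y)^2$ has the sign of $y$. Using this, and then Lemma~\ref{ratio}, we get
$$\frac{\delta(t)}{\Im t}=\frac1\pi\int_\R\frac{\delta(y)\,dy}{|t-y|^2}\le\frac1\pi\int_{-\infty}^1\frac{\delta(y)\,dy}{(1-y)^2}\le-\rho_j+\frac3{2(b-1)}\le0.$$
Thus $\theta(e^{i\psi})\le\arg g_0(e^{i\psi})=(3\pi+\psi)/4<\pi$.
\end{proof}

\subsection{The proof of Theorem 3}

Consider a slab $p_j\le|t|\le p_{j+1}$, $0\le j\le m$. If $(p_j,p_{j+1})$ has type 2, then \eqref{theta}, Proposition~\ref{cut} and the maximum principle give $0<\theta<\pi$ at its points in $\mathbb H$. By \eqref{level}, $x_1$ is strictly monotone on each level curve of $x_3$. If the arc has type 1, then $\pi/2<\theta<3\pi/2$, and $x_2$ is strictly monotone instead. So $X$ is injective on the closed quarter.

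On this quarter $x_\nu\ge0$, with equality only on $K_\nu$. Hence the four quarters lie in four different quadrants, and they meet only along their common boundary arcs. \qed

\section{Adding a Ring of Necks}

\begin{theorem}
Let $m\ge2$ and $n\in\{m,m+2\}$, and let $\ell\ge2$ be even. There is a complete, properly embedded minimal surface of finite total curvature with $m+2$ ends and genus $(m+n)/2+\ell$.
\end{theorem}

We attach $\ell$ handles to the Riemann surfaces of Section~1.2, at a distance $R$ of order $e^{c/\eps}$. We then compute the gradient of $W$ as $\eps\to0$. After rescaling, it converges to the product of the field in Theorem~2 with a field that has a nondegenerate zero. This gives a critical point. Finally we check that the corresponding map is conformal and injective.

\subsection{The surfaces}

Let $b\in\cP$ lie in a compact isolating neighborhood of $\cK$, and let $\Sigma_b$ be its Riemann surface, with the coordinates $w$. For small $\eps>0$, change the growth rates to
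$$\beta_j=(2j-3)\eps\quad(1\le j\le m),\qquad\beta_{m+1}=2,\qquad\beta_0=-\sum_{j\ge1}\beta_j.$$
We call the ends at $p_2$ and $p_1$ the upper ($+$) and the lower ($-$) \emph{sheet}. Their growth rates are $\pm\eps$. The complement of the ends $\{|w|>L\}$ is the \emph{core}.

The new parameters are $\lambda$ near $1$ and small vectors $\xi,\delta,\sigma\in\C^\ell$, indexed by $k\in\mathbb Z/\ell$, with $\sum\xi_k=0$. Put
$$H=\log\frac{p_2}{p_1},\qquad R=e^{\lambda H/2\eps},\qquad c=\frac{\eps(1+\lambda)}{\lambda(\ell+1)},$$
$$w_k=Re^{2\pi ik/\ell+\xi_k},\qquad w_k^\pm=w_k\pm\tfrac12\eps\delta_k,\qquad\kappa_k=\tfrac14c^2e^{\sigma_k}.$$
Near $w_k^\pm$ let $\zeta^\pm=w-w_k^\pm$. Remove the disks $|\zeta^\pm|<|\kappa_k|^{1/2}$ from the two sheets, and glue by
$$\zeta^+\,\overline{\zeta^-}=\kappa_k.$$
The coordinates on the two sheets have opposite orientations, so the result is a Riemann surface. Its genus is $(m+n)/2+\ell$.

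We keep both reflections by imposing two conditions. The substitution $k\mapsto-k$ conjugates $\xi$, $\delta$ and $\sigma$. The substitution $k\mapsto k+\ell/2$ fixes $\xi$ and $\sigma$, and changes the sign of $\delta$. In particular $\sum\delta_k=0$.

Let $X$ and $W_\eps$ be the harmonic map and the energy of this surface, as in Section~1.1. Write $\Res_k^\pm$ for $\frac1{2\pi i}\oint(\cdot)\,d\zeta^\pm$ around the $k$th neck, with $q$ taken in the coordinate $\zeta^\pm$. By \eqref{var}, the derivative of $W_\eps$ is the sum of the integrals in the core that belong to $b$, and of
\begin{equation}\label{neckvar}
c_0\Re\sum_k\Bigl(\dot w_k^+\Res_k^+q+\dot w_k^-\Res_k^-q+\frac{\dot\kappa_k}{\kappa_k}\Res_k^+\zeta^+q\Bigr).
\end{equation}

\subsection{The forces on the necks}

All estimates below are uniform in the parameters as $\eps\to0$. Note that $1/R$ is smaller than any power of $\eps$.

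\begin{lemma}\label{force}
On compact subsets of $\Sigma_b$, the map $X$ converges to the harmonic map of Section~1.2. Moreover,
\begin{align}
\Res_k^+q+\Res_k^-q&=c\Bigl(\frac{\eps-\ell c}{w_k}+\sum_{l\ne k}\frac c{w_k-w_l}\Bigr)+o(\eps^2/R),\label{r1}\\
\Res_k^+q-\Res_k^-q&=\frac{\eps^2\,\overline{\delta_k}}{\lambda H}+o(\eps^2),\label{r2}\\
\Res_k^+\zeta^+q&=\tfrac14c^2(1-e^{\sigma_k})+o(\eps^2).\label{r3}
\end{align}
\end{lemma}

\begin{proof}
Let $v$ be one of $x_1,x_2,x_3$. Around $w_k^\pm$, split it as
$$v=v_k^\pm\pm\varphi_k\log|\zeta^\pm|+e_k^\pm.$$
Here $v_k^\pm$ is harmonic across the removed disk, while $e_k^\pm$ is harmonic outside that disk and vanishes at infinity. Comparing Fourier series on the neck gives
\begin{equation}\label{match}
e_k^\pm(\zeta^\pm)=v_k^\mp(\zeta^\mp)-v_k^\mp(0),\qquad v_k^+(0)-v_k^-(0)=-\varphi_k\log|\kappa_k|.
\end{equation}
Let $\Phi=\max|\varphi_k|$, and let $D$ be the maximum of all $|\nabla v_k^\pm|$ on $|\zeta^\pm|\le1$. By \eqref{match}, $|e_k^\pm|\le C\eps^2D/|\zeta^\pm|$.

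Let $v^0$ be the harmonic function on $\Sigma_b$, without necks, that has the same singular parts at the ends as $v$. There is a function $\Gamma_k$ on $\Sigma_b$, harmonic except at $w_k^\pm$, which on the two sheets is
$$\Gamma_k=\pm\log\frac{|w-w_k^\pm|}{R\,|w|}+O(1),$$
and which is $O(1)$ elsewhere. To construct it, cut off the logarithms in a fixed annulus, where they are bounded with their derivatives. The resulting Laplacian is bounded and has integral zero, so it can be removed by a bounded correction.

Cut off the $e_k^\pm$ in the same annulus. Then $v-v^0-\sum\varphi_k\Gamma_k-\sum e_k^\pm$ extends to a bounded function on $\Sigma_b$. Its Laplacian is $O(\eps^2D/R)$ and is supported in that annulus. After adding a constant to $v$, we therefore have
\begin{equation}\label{expand}
v=v^0+\sum\varphi_k\Gamma_k+\sum e_k^\pm+O(\eps^2D/R).
\end{equation}
The remainders in these two formulas are bounded harmonic functions far out on each end.

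Differentiating \eqref{expand} gives $D\le C(1+\Phi/R+\eps^2D/R^2)$. Inserting \eqref{expand} in the second equation of \eqref{match} gives
$$2\Bigl(\varphi_k+\sum_l\varphi_l\Bigr)\log R=v^0(w_k^+)-v^0(w_k^-)+O\bigl(\Phi|\log\eps|+\eps^2D/R\bigr).$$
The difference on the right is bounded. Hence $D=O(1)$ and $\Phi=O(\eps)$, and \eqref{expand} gives the convergence of $X$.

For $v=x_3$, the difference is $H+2\eps\log R+o(1)=H(1+\lambda)+o(1)$. For $v=x_1+ix_2$, it is $\eps\delta_k+O(1/R)$. So the vector $\varphi_k=(\varphi_k^1,\varphi_k^2,\varphi_k^3)$ belonging to $X$ satisfies
\begin{equation}\label{flux}
\varphi_k^3=c+o(\eps),\qquad\varphi_k^1+i\varphi_k^2=\frac{\eps^2\delta_k}{\lambda H}+o(\eps^2).
\end{equation}

Now expand $\partial X=\sum_jA^\pm_j(\zeta^\pm)^j$ on the $k$th neck. By definition $A^\pm_{-1}=\pm\varphi_k/2$. By \eqref{expand} and \eqref{flux}, the first two components of $A_0^\pm$ are $(\frac12,-\frac i2)+O(\eps^2/R)$. The third is
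$$\pm\frac12\Bigl(\frac{\eps-\ell c}{w_k}+\sum_{l\ne k}\frac c{w_k-w_l}\Bigr)+o(\eps/R).$$
By \eqref{match}, $A^+_{-2}=-\kappa_k\overline{A_0^-}$. Cauchy's estimates on a disk of radius comparable to $R$, together with \eqref{match}, show that the coefficients with $j\ge1$ or $j\le-3$ contribute only $O(R^{-2})$ to the residues. Thus
\begin{align*}
\Res_k^\pm q&=2A_0^\pm\cdot A_{-1}^\pm+O(R^{-2}),\\
\Res_k^+\zeta^+q&=A_{-1}^+\cdot A_{-1}^++2A_0^+\cdot A_{-2}^++O(R^{-2}).
\end{align*}
The horizontal components contribute $\pm\frac12(\varphi_k^1-i\varphi_k^2)+O(\eps^4/R)$ to $\Res^\pm_kq$. The main terms cancel in the sum and add in the difference. Formulas \eqref{r1}--\eqref{r3} follow.
\end{proof}

\subsection{A critical point}

We insert Lemma~\ref{force} in \eqref{neckvar}, one group of variables at a time.

Since $\sum_{k\ne l}w_k/(w_k-w_l)=\ell(\ell-1)/2$, the derivative with respect to $\log R$ alone is
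$$c_0\ell c\Bigl(\eps-\frac{(\ell+1)c}2\Bigr)+o(\eps^2)=c_0\ell c\,\eps\,\frac{\lambda-1}{2\lambda}+o(\eps^2).$$
The derivatives of $\log R$ with respect to $\lambda$ and $b$ are of order $1/\eps$, and the $\kappa_k$ contribute only $O(\eps^2)$. Hence
$$\partial_\lambda W_\eps=\frac{c_0\ell cH}{4\lambda}(\lambda-1)+o(\eps),\qquad\nabla_bW_\eps=\nabla W+o(1).$$
For the remaining variables we find
\begin{align*}
\nabla_\xi W_\eps&=c_0c^2\,\nabla\sum_{k<l}\log|w_k-w_l|+o(\eps^2),\\
\nabla_\delta W_\eps&=\frac{c_0\eps^3}{4\lambda H}\,\nabla|\delta|^2+o(\eps^3),\\
\nabla_\sigma W_\eps&=\tfrac14c_0c^2\,\nabla\Re\sum_k(\sigma_k-e^{\sigma_k})+o(\eps^2).
\end{align*}
Each of the three functions on the right has a critical point at the origin. The last two are clearly nondegenerate. The Hessian of the first is
$$\Re\sum_{k<l}\frac{(\xi_k-\xi_l)^2}{4\sin^2(\pi(k-l)/\ell)},$$
which is nondegenerate on $\{\sum\xi_k=0\}$. All three Hessians are invariant under the reflections, so they remain nondegenerate on the subspace of parameters we are using.

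Multiply each of the five groups of components of $\nabla W_\eps$ by a suitable positive function. The resulting field converges uniformly to the product of $\nabla W$ with a gradient field that has a nondegenerate zero at $(\lambda,\xi,\delta,\sigma)=(1,0,0,0)$. By Theorem~2, (C1) and (C2), for small $\eps$ it has a nonempty compact invariant set in any fixed small isolating neighborhood of $\cK\times\{(1,0,0,0)\}$.

The function $W_\eps$ increases strictly along nonconstant orbits, so this set contains a critical point of $W_\eps$. Choose a sequence $\eps\to0$ along which these critical points converge. The limit lies in $\cK\times\{(1,0,0,0)\}$, so its first component is a tower.

\subsection{Conformality}

The energy is also defined for neck parameters that are not symmetric, and it is invariant under the reflections. So our points are critical with respect to all the $w_k^\pm$ and $\kappa_k$. Thus every residue in \eqref{neckvar} vanishes, and hence so do the integrals in the core. We show that $Q=0$ for small $\eps$.

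On each sheet write $q=q_*^\pm+\sum_kq_k^\pm$. Here $q_k^\pm$ is the part of the Laurent series at $w_k^\pm$ with negative exponents, and $q_*^\pm$ is holomorphic and $O(w^{-2})$ on the whole sheet. On the $k$th neck, the two representations of $Q$ are related by
$$q(\zeta^+)=\overline{q(\zeta^-)}\,\kappa_k^2\,(\zeta^+)^{-4}.$$
So the three vanishing residues are the coefficients with exponents $-1$, $-2$ and $-3$, up to nonzero factors and conjugation. It follows that $q_k^\pm$ is the transform of the regular part $q_*^\mp+\sum_{l\ne k}q_l^\mp$ on the other sheet.

Let $\mu$ be the maximum modulus of these regular parts on the removed disks. Then $|q_k^\pm|\le\mu|\kappa_k|^2|\zeta^\pm|^{-4}$. Let $M$ be the supremum of $|Q|$ on a fixed compact neighborhood of the core. By the maximum principle, $|q_*^\pm|\le C(M+\mu R^{-4})|w|^{-2}$. Hence
$$\mu\le CMR^{-2}+C\mu R^{-4},$$
and so $\mu\le C'MR^{-2}$.

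If $Q\ne0$ along a subsequence, then $Q/M$ therefore converges, along a further subsequence, to a nonzero differential on the limit surface $\Sigma_b$. This differential respects the reflections and has at most double poles at the punctures. All its integrals in the core vanish. This contradicts Lemma~\ref{test}.

\subsection{The proof of Theorem 4}

It remains to see that $X$ is an embedding for small $\eps$. Fix large constants $L$ and $N$, and consider three kinds of regions.

On a fixed neighborhood of the core, $X$ converges smoothly to a tower, which is embedded by Theorem~3.

On the $k$th neck, for $|\zeta^\pm|\le4N\eps$, the proof of Lemma~\ref{force} gives
$$X=\text{const}+\bigl(\zeta^++\overline{\kappa_k/\zeta^+},\ c\log|\zeta^+|\bigr)+o(\eps).$$
Since $\sigma\to0$, the neck converges smoothly, after scaling by $1/\eps$, to a piece of a vertical catenoid. The upper sheet is attached to its upper end.

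The rest of the surface consists of the ends, with the disks $|\zeta^\pm|<N\eps$ removed. There \eqref{expand} shows that $x_1+ix_2-w$ is bounded and that its gradient is at most $C(L^{-2}+N^{-2})+o(1)$. Any two points of such a region are joined within it by a path at most twice as long as their distance. So each region is mapped onto a graph over the horizontal plane.

The two sheets are graphs over the domain that lies outside a disk of radius $2L$ about the origin and outside disks of radius $2N\eps$ about the axes of the necks. The upper sheet is above the lower one on the boundary of this domain. It is also above it at infinity, since $\beta_2>\beta_1$. By the maximum principle for minimal graphs, it is above it everywhere.

Finally, $\pm\Gamma_k\le C$ on the sheet $\pm$, and $\varphi_k^3>0$. Up to errors $O(L^{-2})+o(1)$, formula \eqref{expand} therefore gives
$$x_3\le\log p_2+\eps\log|w|\ \text{ on the upper sheet},$$
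$$x_3\ge\log p_1-\eps\log|w|\ \text{ on the lower sheet}.$$
With the same errors, $x_3=\log p_j+\beta_j\log|w|$ on the ends $3\le j\le m$. Both $p_j$ and $\beta_j$ increase strictly with $j$, and for large $L$ the top and bottom ends lie above and below all the others. Hence the other ends are disjoint from each other, from the two sheets and from the necks.

Thus $X$ is a minimal embedding. Since $x_1+ix_2\sim w$ on each end and $\partial X$ is meromorphic at the punctures, it is complete and proper, and it has finite total curvature. \qed

\medskip

For $r\ge4$, the towers have genus $r-2$ and $r-1$, and Theorem~4 adds any positive even number to either value. This completes the proof of the Main Theorem.

\end{document}
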